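\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\setenumerate[1]{label=(\alph*)}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\ALG}{\mathrm{ALG}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\Inf}{\mathrm{Inf}}
\newcommand{\dd}{\,\mathrm{d}}

\title{Non-clairvoyant scheduling under packing constraints:\\
{\large From worst-case instances to utility design}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Data centers and communication networks divide many resources among jobs whose sizes become known only on completion. Polytope scheduling models such systems by requiring the processing rates to satisfy arbitrary packing constraints. On a single machine, with all jobs present from the start, ignorance of the sizes costs a factor of exactly $2$ in total weighted completion time. The same guarantee has recently been obtained on unrelated machines. We ask whether any algorithm achieves it on every polytope.

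The answer is negative. Every deterministic non-clairvoyant algorithm has competitive ratio larger than $8/3$, and randomized algorithms are also bounded away from $2$. To prove the first claim, we describe a family of instances by a few aggregate quantities, and show that each choice of these quantities can be enforced against every deterministic algorithm. We then design local utilities whose equilibria give a $2.887$-competitive algorithm under arbitrary release dates. The optimal deterministic ratio is thereby determined to within $9\%$.
\end{abstract}

\section{Introduction}

A scheduler in a shared computing facility knows which resources each job uses, but rarely knows how long the job will need them. The \emph{polytope scheduling problem} of Im, Kulkarni and Munagala \cite{IKM} captures this situation. At each instant the scheduler picks a vector of rates from a known packing polytope, with the aim of minimizing the total weighted completion time. Parallel and unrelated machines, multi-resource clusters and broadcast channels all correspond to particular polytopes. An algorithm is \emph{non-clairvoyant} if it learns the size of a job only when the job finishes.

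Motwani, Phillips and Torng \cite{MPT} proved that no such algorithm is better than $2$-competitive, already on one machine. Matching algorithms have since been found for increasingly rich environments \cite{JLM,JLZ}. For general polytopes, J\"ager, Lindermayr and Megow \cite{JLM} point out that the best lower bound is still the single-machine one. To our knowledge, it has remained possible that the interaction between resources adds nothing to the cost of non-clairvoyance.

\medskip
\noindent\fbox{\parbox{0.975\textwidth}{Our {\bf goal} is to decide whether the ratio $2$ is attainable under general packing constraints, and to locate the best ratio that a deterministic algorithm can guarantee.}}
\medskip

We take our approach from Paccagnan's work on the price of anarchy of resource allocation games \cite[Ch.~10]{Pac}. There, an instance is reduced to aggregate variables, and the equilibrium conditions are relaxed to their sum. A symmetric construction turns each feasible point of the relaxation back into a game, while the dual program certifies performance and guides the design of the utilities. We carry this scheme over to an online problem. The main new difficulty is that the symmetric construction has to work against an arbitrary algorithm, which knows the polytope and may break its symmetry on purpose.

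\subsection{Outline and contributions}

{\bf Outline.} Section~\ref{sec:prelim} fixes the model. Section~\ref{sec:lower} contains the lower bounds, and Section~\ref{sec:design} the utility design. Each of the latter two ends with an appendix holding its proofs.

\medskip\noindent{\bf Contributions.}
\begin{enumerate}
\item Our main result is that every deterministic non-clairvoyant algorithm has competitive ratio larger than $8/3$, even when all jobs are released at time zero (Corollary~\ref{cor:83}). It follows from a realization theorem (Theorem~\ref{thm:real}), which converts any feasible point of an explicit program into a lower bound (Theorem~\ref{thm:program}).
\item Randomization does not restore the ratio $2$ (Theorem~\ref{thm:rand}). Together with (a), this settles the attainability question for all non-clairvoyant algorithms.
\item As a companion result, we give a performance certificate for a class of local utilities (Theorem~\ref{thm:cert}), and use it to obtain a $2.887$-competitive rule under arbitrary release dates (Theorem~\ref{thm:design}).
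\end{enumerate}
We do not determine the optimal ratio exactly, and the margin above $2$ in (b) is very small.

\subsection{Related work}

\subsubsection*{Polytope scheduling}
The standard algorithm is Proportional Fairness, which maximizes the weighted sum of the logarithms of the rates \cite{Kelly}. Its ratio on general polytopes was first bounded by a constant in \cite{IKM}, and the constant was reduced from $128$ to $27$ in \cite{JLM}. The latter work also obtains the ratio $2$ for unweighted jobs with a common release date on related machines and under restricted assignment. J\"ager, Lindermayr and Zondervan \cite{JLZ} extend the single-machine guarantee to unrelated machines and to further polytopes. Our lower bounds show that no algorithm extends it to all of them.

The lower bound $2.19$ in \cite{JLM} uses release dates and concerns Proportional Fairness only. The general lower bound in \cite{IKM} concerns flow time. For \emph{clairvoyant} online scheduling on unrelated machines, Bienkowski, Kraska and Liu \cite{BKL} obtain the deterministic ratio $3$. In the preemptive case, Theorem~\ref{thm:design} gives a smaller ratio without knowledge of the sizes.

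\subsubsection*{Lower bound techniques}
Our construction uses several known ideas. Matching job sizes to capacities, so that only a clairvoyant schedule keeps all capacity busy, is the basis of the makespan bounds of Shmoys, Wein and Williamson \cite{SWW}. Forcing an algorithm to behave symmetrically is the theme of Vondr\'ak's symmetry gap \cite{Von}. Low-degree influences are a standard tool in hardness of approximation \cite{KKMO}. Decoupling independent projects by a price on time is Whittle's relaxation \cite{Whi}. Finally, Theorem~\ref{thm:rand} perturbs a single-machine instance with decreasing hazard rate, a setting in which serving the least-served job is known to be optimal \cite{RS}.

\section{Mathematical preliminaries}\label{sec:prelim}

A \emph{packing polytope} on a finite set $J$ is a set $\cP=\{y\in\R^J_{\ge0}: By\le\mathbf 1\}$, where $B$ is a nonnegative matrix with no zero column. For $y\ge0$ we write $\|y\|_{\cP}\coloneqq\max_d (By)_d$. This function is monotone, positively homogeneous and subadditive.

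\begin{definition}[Polytope scheduling, \cite{IKM}]
An instance consists of a packing polytope $\cP$ on a set $J$ of jobs, with weights $w_j>0$, release dates $r_j\ge0$ and sizes $p_j>0$. A schedule is a measurable map $t\mapsto y(t)\in\cP$ with $y_j(t)=0$ for $t<r_j$. The service of job $j$ at time $t$ is $\int_0^t y_j$, and its completion time $C_j$ is the first time at which the service reaches $p_j$. The cost is $\sum_j w_jC_j$, and $\OPT$ denotes the optimal cost.
\end{definition}

Completed jobs always receive rate zero. If all release dates are zero, the cost equals $\int_0^\infty W(t)\dd t$, where $W(t)$ is the weight unfinished at time $t$.

\begin{definition}[Non-clairvoyant algorithm]
A non-clairvoyant algorithm learns $w_j$ and the $j$-th column of $B$ at time $r_j$, and is notified of the completion of job $j$ at time $C_j$. It receives no other information. It is $\rho$-competitive if its cost $\ALG$ satisfies $\E[\ALG]\le\rho\,\OPT$ on every instance, where the expectation is over its internal randomness.
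\end{definition}

No bound on computation is imposed. Both lower bounds use many copies of one polytope that compete for time.

\begin{definition}[Time sharing]
For a packing polytope $\cQ$, let
\[
\cQ^{(n)}\coloneqq\Bigl\{(y^1,\dots,y^n)\ge0:\ \sum_{i=1}^n\|y^i\|_{\cQ}\le1\Bigr\}.
\]
The clock of copy $i$ in a schedule is $X_i(t)\coloneqq\int_0^t\|y^i(s)\|_{\cQ}\dd s$.
\end{definition}

The set $\cQ^{(n)}$ is a packing polytope, with one constraint for each way of choosing a constraint in every copy. The clocks satisfy $\sum_iX_i(t)\le t$.

The upper bound uses the first-order optimality condition for a concave program, in the following form.

\begin{proposition}[Equilibrium inequality, \cite{Kelly}]\label{prop:vi}
Let $A\subseteq J$ and $c_j>0$ for $j\in A$. If $y$ maximizes $\sum_{j\in A}c_j\ln y_j$ over $\cP$, then $y_j>0$ on $A$ and
\[
\sum_{j\in A}c_j\frac{z_j}{y_j}\le\sum_{j\in A}c_j\qquad\forall z\in\cP.
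\]
\end{proposition}

\section{Lower bounds for all algorithms}\label{sec:lower}

In this section all release dates are zero. We first reduce the construction of hard instances to the choice of two finite sequences, then make an explicit choice, and finally consider randomized algorithms. The proofs are in Section~\ref{app:lower}.

\subsection{Primal formulation}

\subsubsection*{An informal introduction}
The construction has four steps.

\smallskip\noindent{\bf\emph{Step 1:}} consider a group of jobs of total weight one, processed in phases $0,\dots,K$. Let $\omega_k$ be the weight that survives to phase $k$. Suppose for now that the survivors are served equally, each having service $a_k$ at the end of that phase.

\smallskip\noindent{\bf\emph{Step 2:}} keep one aggregate constraint per phase. It limits the weighted sum of the rates of the survivors to the weighted sum $G_k$ of their sizes. A clairvoyant schedule then finishes the whole group in one unit of time. Under equal service, phase $k$ takes time $\omega_k(a_k-a_{k-1})/G_k$, and these times add up to more than one.

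\smallskip\noindent{\bf\emph{Step 3:}} remove the assumption of equal service. The polytope must not disclose the survivors, so it has to contain the constraints of many possible futures. An algorithm can load these additional constraints in order to slow down the optimum. We prevent this by using a family of constraints that is closed under intersection.

\smallskip\noindent{\bf\emph{Step 4:}} let many groups compete for time, each with its own hidden scale. The algorithm then pays both for not knowing which groups are short and for the capacity it leaves idle within each group.

\subsubsection*{The program}

\begin{definition}[Profile]
A profile consists of an integer $K\ge1$ and numbers
\[
1=\omega_0>\omega_1>\dots>\omega_K>\omega_{K+1}=0,\qquad 0=a_{-1}<a_0<\dots<a_K .
\]
For $0\le k\le K$ we set
\begin{equation}\label{eq:profile}
G_k\coloneqq\sum_{i=k}^K(\omega_i-\omega_{i+1})a_i,\qquad
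\tau_k\coloneqq\frac{\omega_k(a_k-a_{k-1})}{G_k},\qquad
T_k\coloneqq\sum_{i=0}^k\tau_i,
\end{equation}
and $T_{-1}\coloneqq0$.
\end{definition}

Note that $T_0=a_0/G_0<1$. The next theorem carries out Step 3.

\begin{theorem}[Every profile can be enforced]\label{thm:real}
Fix a profile and $0<\eta<\omega_K$. There is a packing polytope $\cQ$, on jobs of total weight one, with the following property. For every scale $u>0$ there is a deterministic rule that observes the rates $y(t)$ and declares jobs complete so that, with $X(t)=\int_0^t\|y\|_{\cQ}$,
\begin{enumerate}
\item no job is complete while $X<uT_0$, and all jobs are complete once $X=uT_K$;
\item while $uT_{k-1}\le X<uT_k$, the unfinished weight is at least $\omega_k-\eta$;
\item when $X=uT_K$, the vector $x$ of services satisfies $\|x\|_{\cQ}\le(1+\eta)u$.
\end{enumerate}
\end{theorem}

The polytope and the weights do not depend on $u$. This allows the scale to be hidden, as required in Step 4.

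\begin{theorem}[Lower bound from a profile]\label{thm:program}
For a profile, define
\begin{equation}\label{eq:Phi}
\varphi(\mu)\coloneqq\min\Bigl\{1,\ \min_{0\le k\le K}\bigl[\omega_{k+1}+\mu(T_0+T_k)\bigr]\Bigr\},\qquad
\Phi\coloneqq\frac14\int_0^\infty\frac{\varphi(\mu)}{\mu^{3/2}}\dd\mu .
\end{equation}
If a deterministic non-clairvoyant algorithm is $\rho$-competitive on all instances with zero release dates, then $\rho\ge\Phi^2$.
\end{theorem}

\begin{remark}[Connection with \cite{MPT}]
A single machine corresponds to the degenerate case $K=0$. Then $T_0=1$ and $\varphi(\mu)=\min\{1,2\mu\}$, so that \eqref{eq:Phi} returns $\Phi^2=2$.
\end{remark}

\subsection{An explicit bound}

We apply Theorem~\ref{thm:program} to profiles in which about three quarters of the weight finishes at the end of phase $0$, while the remaining sizes have a Pareto tail of index three.

\begin{corollary}[Deterministic lower bound]\label{cor:83}
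Let $z>4$ solve $z=9+\ln(z/4)$. Every deterministic non-clairvoyant algorithm for polytope scheduling has competitive ratio at least
\[
\frac29\Bigl(z+2+\frac1z\Bigr)>\frac83,
\]
even when all jobs are released at time zero.
\end{corollary}

\subsection{The case of randomized algorithms}

The rule of Theorem~\ref{thm:real} reacts to the algorithm, so it cannot be used against a randomized one. A different instance still separates general polytopes from the single machine.

\begin{theorem}[Randomized lower bound]\label{thm:rand}
There is a constant $\gamma>0$ such that no randomized non-clairvoyant algorithm for polytope scheduling is $(2+\gamma)$-competitive, even when all jobs are released at time zero.
\end{theorem}

We start from a single-machine instance on which the ratio $2$ is asymptotically tight, and attach light jobs that can run alongside the original ones. The optimum finishes most of the light jobs at no extra cost. A non-clairvoyant algorithm often cannot, and must then either postpone them or delay the original jobs.

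\subsection{Appendix}\label{app:lower}

\subsubsection*{Proof of Theorem~\ref{thm:real}}
\begin{proof}
For $1\le k\le K$ let
\[
\varepsilon_k\coloneqq\frac{\omega_k}{\omega_{k-1}},\qquad V_k\coloneqq\frac{G_k}{G_{k-1}}.
\]
The sequence $G_k$ is strictly decreasing, while the average $G_k/\omega_k$ is strictly increasing. Hence $0<\varepsilon_k<V_k<1$. Choose, in this order, an integer $R\ge T_K/\eta$, an integer $d\ge1$, a number $\delta>0$ and an integer $M$ with
\begin{equation}\label{eq:params}
R\Bigl(\max_k\frac{\varepsilon_k}{V_k}\Bigr)^d\le1,\qquad
K(K+1)\delta\le\eta\bigl(\min_kV_k\bigr)^d,\qquad
M\ge\frac{dR^2}{\delta^2}.
\end{equation}

\noindent{\bf Step 1: the polytope.}
Let $\mathcal E=\{1,\dots,K\}\times\{1,\dots,M\}$. The jobs are the points $\xi\in\{0,1\}^{\mathcal E}$. The weight of a job is its probability under the product measure in which $\xi_{(k,m)}=1$ with probability $\varepsilon_k$. In this proof $\E$ refers to that measure. For $S\subseteq\mathcal E$ put
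\[
\xi_S\coloneqq\prod_{e\in S}\xi_e,\qquad V(S)\coloneqq\prod_{(k,m)\in S}V_k .
\]
Viewing a rate vector as a function of $\xi$, define
\[
\cQ\coloneqq\bigl\{y\ge0:\ y(\xi)\le R\ \ \forall\xi,\quad \E[y\,\xi_S]\le V(S)\ \ \forall S\subseteq\mathcal E\bigr\}.
\]

\noindent{\bf Step 2: the rule.}
Phase $l$ is the period in which $uT_{l-1}\le X<uT_l$. Let $u\,x_l(\xi)$ be the service that job $\xi$ receives in this phase. By subadditivity,
\begin{equation}\label{eq:phase}
\|x_l\|_{\cQ}\le\tau_l .
\end{equation}
Any job whose total service reaches $Ru$ is declared complete immediately. Thus $\sum_lx_l\le R$ pointwise.

The other completions occur at the ends of phases. The functions
\[
\chi_U\coloneqq\prod_{(k,m)\in U}\frac{\xi_{(k,m)}-\varepsilon_k}{\sqrt{\varepsilon_k(1-\varepsilon_k)}},\qquad U\subseteq\mathcal E,
\]
form an orthonormal basis. For a function $f$ and $e\in\mathcal E$, let
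\[
\Inf_e(f)\coloneqq\sum_{U\ni e,\ |U|\le d}\E[f\chi_U]^2 .
\]
Parseval's identity gives $\sum_e\Inf_e(f)\le d\,\E[f^2]$. At the end of phase $k-1$, where $1\le k\le K$, the functions $x_0,\dots,x_{k-1}$ are known and $\sum_{l<k}\E[x_l^2]\le R^2$. By averaging and \eqref{eq:params}, some coordinate $e_k=(k,m_k)$ satisfies
\begin{equation}\label{eq:inf}
\sum_{l<k}\Inf_{e_k}(x_l)\le\delta^2 .
\end{equation}
The rule picks the first such coordinate, and declares complete all unfinished jobs with $\xi_{e_k}=0$. At the end of phase $K$ it declares all remaining jobs complete.

\smallskip\noindent{\bf Step 3: claims (a) and (b).}
Since $y(\xi)\le R\|y\|_{\cQ}$, no job reaches service $Ru$ before $X=u>uT_0$. This proves (a). The constraint for $S=\emptyset$ bounds the weighted total service by $uT_K$. Hence the jobs that ever reach service $Ru$ have weight at most $T_K/R\le\eta$. All other jobs with $\xi_{e_1}=\dots=\xi_{e_k}=1$ are unfinished in phase $k$. This event has weight $\varepsilon_1\cdots\varepsilon_k=\omega_k$, which proves (b).

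\smallskip\noindent{\bf Step 4: claim (c).}
Let $\bar x=\sum_lx_l$. We know that $\bar x\le R$, so it remains to show that $\E[\bar x\,\xi_S]\le(1+\eta)V(S)$ for every $S$. If $|S|>d$, then \eqref{eq:params} gives
\[
\E[\bar x\,\xi_S]\le R\prod_{(k,m)\in S}\varepsilon_k\le V(S).
\]
Suppose now that $|S|\le d$. Let $I=\{k:e_k\in S\}$, and fix a phase $l$.

Consider $k>l$ and a set $S'\subseteq S$ containing $e_k$. The function $(\xi_{e_k}-\varepsilon_k)\xi_{S'\setminus\{e_k\}}$ has norm at most one, and lies in the span of the $\chi_U$ with $e_k\in U\subseteq S'$. By \eqref{eq:inf} and the Cauchy--Schwarz inequality,
\[
\E[x_l\,\xi_{S'}]\le\varepsilon_k\,\E[x_l\,\xi_{S'\setminus\{e_k\}}]+\delta .
\]
Let $S_l=S\setminus\{e_{l+1},\dots,e_K\}$. Removing these coordinates one at a time yields
\begin{equation}\label{eq:future}
\E[x_l\,\xi_S]\le\E[x_l\,\xi_{S_l}]\prod_{k>l,\ k\in I}\varepsilon_k+K\delta .
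\end{equation}
Next, $x_l$ vanishes unless $\xi_{e_1}=\dots=\xi_{e_l}=1$. We may therefore add $e_1,\dots,e_l$ to $S_l$ without changing the expectation. Applying \eqref{eq:phase} to the constraint of the enlarged set,
\begin{equation}\label{eq:past}
\E[x_l\,\xi_{S_l}]\le\tau_l\,V(S_l)\prod_{k\le l,\ k\notin I}V_k .
\end{equation}
Since $V(S_l)=V(S)/\prod_{k>l,\,k\in I}V_k$, summing \eqref{eq:future} and \eqref{eq:past} over $l$ gives
\[
\E[\bar x\,\xi_S]\le V(S)\sum_{l=0}^K\tau_l\prod_{k\le l,\ k\notin I}V_k\prod_{k>l,\ k\in I}\frac{\varepsilon_k}{V_k}+K(K+1)\delta .
\]
The sum is at most one by Lemma~\ref{lem:mix} below. The last term is at most $\eta V(S)$ by \eqref{eq:params}.
\end{proof}

\begin{lemma}\label{lem:mix}
For every profile and every $I\subseteq\{1,\dots,K\}$,
\[
\sum_{l=0}^K\tau_l\prod_{1\le k\le l,\ k\notin I}V_k\prod_{k>l,\ k\in I}\frac{\varepsilon_k}{V_k}\le1 .
\]
\end{lemma}
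\begin{proof}
Let $f_k=\omega_ka_k/G_k$, so that $f_0=\tau_0$ and $f_K=1$. From \eqref{eq:profile} and the identity $G_{k-1}-\omega_{k-1}a_{k-1}=G_k-\omega_ka_{k-1}$ we obtain
\begin{equation}\label{eq:ids}
f_k=\frac{\varepsilon_k}{V_k}f_{k-1}+\tau_k,\qquad 1-f_{k-1}=V_k(1-f_k+\tau_k).
\end{equation}
Set $(\alpha_0,\beta_0)=(\tau_0,1)$ and
\[
(\alpha_k,\beta_k)=
\begin{cases}
\bigl(\frac{\varepsilon_k}{V_k}\alpha_{k-1}+\tau_k\beta_{k-1},\ \beta_{k-1}\bigr)&\text{if }k\in I,\\[1mm]
\bigl(\alpha_{k-1}+\tau_kV_k\beta_{k-1},\ V_k\beta_{k-1}\bigr)&\text{if }k\notin I.
\end{cases}
\]
The sum in the statement equals $\alpha_K$. Let $D_k=\alpha_k-\beta_kf_k$. We show by induction that $D_k\ge0$ and $D_k+\beta_k\le1$. Both hold for $k=0$.

If $k\in I$, the first identity in \eqref{eq:ids} gives $D_k=(\varepsilon_k/V_k)D_{k-1}\in[0,D_{k-1}]$, while $\beta_k=\beta_{k-1}$. If $k\notin I$, the second identity gives $D_k+\beta_k=D_{k-1}+\beta_{k-1}$, while $\beta_k\le\beta_{k-1}$. Both inequalities are preserved in either case. Finally, $\alpha_K=D_K+\beta_K\le1$.
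\end{proof}

\subsubsection*{Proof of Theorem~\ref{thm:program}}
\begin{proof}
{\bf Step 1: positive rates.}
We may assume that, on each polytope, the rates of unfinished jobs are bounded away from zero. Indeed, fix a positive vector $y^\circ$ in the polytope and $\vartheta\in(0,1)$. Simulate the given algorithm at speed $1-\vartheta$, and add $\vartheta y^\circ$ to the resulting rates. Each job finishes in reality no later than in the simulation. Its size is then known, so the simulation can be continued correctly. The cost grows by a factor of at most $1/(1-\vartheta)$, and $\vartheta$ is arbitrary.

\smallskip\noindent{\bf Step 2: the instances.}
Take $\cQ$ from Theorem~\ref{thm:real}, and run the algorithm on $\cQ^{(n)}$. Apply the rule of that theorem to copy $i$ with scale $u_i$. The scales are independent, and their law consists of the density $\dd\nu=\frac12u^{-3/2}\dd u$ on $[1,U)$ and an atom of mass $U^{-1/2}$ at $U$.

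Define the size of each job as its service when it is declared complete. By Step 1, every job is eventually declared complete, and its service increases strictly until then. Each outcome of the scales therefore gives a valid instance, on which the algorithm reproduces the run just described.

A clairvoyant schedule can process the copies one at a time, in order of increasing scale. By Theorem~\ref{thm:real}(c), copy $i$ takes time at most $(1+\eta)u_i$. Since $\E\min\{u_1,u_2\}=1+\ln U$,
\begin{equation}\label{eq:opt}
\E[\OPT]\le(1+\eta)\Bigl(nU+\frac{n^2}{2}(1+\ln U)\Bigr).
\end{equation}

\noindent{\bf Step 3: one copy.}
Fix a time $t$, a price $\lambda>0$, a copy $i$ and the scales of all other copies. Let $W_i(t)$ be the unfinished weight of copy $i$, and set
\[
Y\coloneqq W_i(t)+\lambda X_i(t),\qquad
g(\mu)\coloneqq\min_{0\le k\le K}\bigl[(\omega_{k+1}-\eta)_++\mu T_k\bigr].
\]
Consider the run in which no job of copy $i$ is ever declared complete, and let $vT_0$ be the clock of that copy at time $t$. The number $v$ does not depend on $u_i$. By Theorem~\ref{thm:real}(a), the actual run agrees with this one until $X_i=u_iT_0$. Using also Theorem~\ref{thm:real}(b),
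\[
Y=1+\lambda T_0v\quad\text{if }u_i>v,\qquad\qquad
Y\ge g(\lambda u_i)\ge\lambda T_0u_i\quad\text{if }u_i\le v .
\]
Let $\bar v$ be the point of $[1,U]$ closest to $v$. Averaging over $u_i$ gives
\[
\E[Y]\ge\int_1^{\bar v}g(\lambda u)\dd\nu+\int_{\bar v}^U\dd\nu+\lambda T_0(\sqrt{\bar v}-1).
\]
The last term vanishes if $v<1$. If $1\le v<U$, it is supplied by the event $u_i>v$, which has probability $v^{-1/2}$. If $v\ge U$, it is supplied by the atom at $U$. Since $\sqrt{\bar v}-1=\int_1^{\bar v}u\dd\nu$, we conclude that
\begin{equation}\label{eq:onecopy}
\E[Y]\ge\int_1^U\min\{1,\ g(\lambda u)+\lambda uT_0\}\dd\nu\ge\int_1^U\bigl(\varphi(\lambda u)-\eta\bigr)_+\dd\nu .
\end{equation}

\noindent{\bf Step 4: all copies.}
Take $\Lambda>1$ large enough that
\[
\Psi\coloneqq\frac14\int_{1/\Lambda}^{\Lambda}\frac{(\varphi(\mu)-\eta)_+}{\mu^{3/2}}\dd\mu>0,
\]
and let $U>\Lambda^2$. For $\Lambda/U\le\lambda\le1/\Lambda$, the substitution $\mu=\lambda u$ shows that the right-hand side of \eqref{eq:onecopy} is at least $2\Psi\sqrt\lambda$. Summing over the copies and using $\sum_iX_i(t)\le t$,
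\[
\E[W(t)]\ge2n\Psi\sqrt\lambda-\lambda t .
\]
For $n\Psi\sqrt\Lambda\le t\le n\Psi\sqrt{U/\Lambda}$ we may take $\lambda=(n\Psi/t)^2$, and obtain $\E[W(t)]\ge n^2\Psi^2/t$. Integrating over this interval,
\[
\E[\ALG]\ge n^2\Psi^2\Bigl(\frac12\ln U-\ln\Lambda\Bigr).
\]
Compare with \eqref{eq:opt}, and let first $n\to\infty$ and then $U\to\infty$. This gives $\rho\ge\Psi^2/(1+\eta)$. Letting $\eta\to0$ and $\Lambda\to\infty$ proves the claim.
\end{proof}

\subsubsection*{Proof of Corollary~\ref{cor:83}}
\begin{proof}
For $q>1$ take $a_k=q^k$ for $0\le k\le K$, and $\omega_k=q^{-3k}/4$ for $1\le k\le K$. For $\omega\in(\omega_{k+1},\omega_k]$ we have $a_k\le\max\{1,(4\omega)^{-1/3}\}$. Integrating this bound gives $G_0\le9/8$, and $G_k\le\frac32\omega_ka_k$ for $k\ge1$. Hence
\[
\tau_0\ge\frac89,\qquad\tau_k\ge\frac23\cdot\frac{q-1}{q}\ge\frac{2\ln q}{3q}\quad(k\ge1).
\]
Write $s=2\mu/9$. For $k<K$ and $\ell=3k\ln q$, it follows that
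\[
\omega_{k+1}+\mu(T_0+T_k)\ge q^{-3}\Bigl[\frac{e^{-\ell}}4+s(8+\ell)\Bigr].
\]
For fixed $\mu>0$, the term $k=K$ in \eqref{eq:Phi} tends to infinity with $K$. Let $K\to\infty$, apply Fatou's lemma, and then let $q\to1$. The supremum of $\Phi$ over all profiles is thus at least
\[
\frac14\sqrt{\frac29}\int_0^\infty\frac{\psi(s)}{s^{3/2}}\dd s,\qquad
\psi(s)\coloneqq\min\Bigl\{1,\ \inf_{\ell\ge0}\Bigl[\frac{e^{-\ell}}4+s(8+\ell)\Bigr]\Bigr\}.
\]
The inner infimum is nondecreasing in $s$. For $s\le1/4$ it equals $s(9-\ln(4s))$, which takes the value one at $s=1/z$. Therefore
\[
\int_0^\infty\frac{\psi(s)}{s^{3/2}}\dd s
=\int_0^{1/z}\frac{9-\ln(4s)}{\sqrt s}\dd s+2\sqrt z
=\frac{2(z+2)}{\sqrt z}+2\sqrt z=\frac{4(z+1)}{\sqrt z}.
\]
Theorem~\ref{thm:program} gives $\rho\ge\frac29(z+2+1/z)$. The function $x-9-\ln(x/4)$ is increasing for $x>1$. It is negative at $x=9.9$, because $e^{0.9}<2.46<2.475$. Thus $z>9.9$ and $z+2+1/z>12$.
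\end{proof}

\subsubsection*{Proof of Theorem~\ref{thm:rand}}
\begin{proof}
Fix $N=10^4$, $\delta=1/(100N)$, $L=0.95N$ and $\epsilon=N\delta^2/20$.

\smallskip\noindent{\bf Step 1: the instances.}
The polytope $\cQ$ has $N$ \emph{main} jobs of weight one, whose rates sum to at most one. It also has two \emph{side} jobs of weight $\epsilon$, whose rates satisfy $y_1\le2$, $y_2\le2$ and $y_1+y_2\le3$. No constraint involves both kinds. We use $\cQ^{(n)}$.

In each copy the side jobs have sizes $L$ and $2L$, in uniformly random order. Each main size $p$ has survival function
\[
F(v)\coloneqq\Pr[p>v]=(1-\delta)e^{-v}+\delta e^{-\delta^2v},
\]
and mean $m\ge1/\delta=100N$. All these choices are independent. The hazard rate $-F'/F$ is nonincreasing and at least $\delta^2$.

Call a copy \emph{typical} if its main sizes sum to a value in $[0.95N,1.05N]$, and let $\pi$ be the probability of this event. With probability at least $0.99$ all $N$ sizes come from the first component of the mixture. Chebyshev's inequality then gives $\pi\ge0.99-0.04=0.95$.

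It suffices to bound the expected cost of an arbitrary deterministic algorithm on this distribution. We may assume that it finishes all jobs almost surely.

\smallskip\noindent{\bf Step 2: the main jobs.}
Let $\theta(v)=\int_0^vF$. Fix $v\ge0$, and put $t=nN\theta(v)$ and $\lambda=-F'(v)/F(v)$. Consider one main job and fix all other sizes. Let $v'$ be the service it would have at time $t$ if it never finished. It is then unfinished with probability $F(v')$, and its expected service is $\theta(v')$. Since the hazard rate is nonincreasing, $F(v')+\lambda\theta(v')$ is minimized at $v'=v$.

Let $I_i(t)\ge0$ be the clock of copy $i$ minus the total service of its main jobs. The total service of all main jobs is at most $t-\sum_iI_i(t)$. Summing over these jobs, their unfinished weight satisfies
\begin{equation}\label{eq:main}
\E[W_{\rm main}(t)]\ge nNF(v)+\delta^2\sum_i\E[I_i(t)].
\end{equation}

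\noindent{\bf Step 3: the side jobs.}
Fix all sizes except the order of the side jobs in copy $i$. Consider the first of them to reach service $L$, with ties broken by index, and let $s\le L$ be the service of the other at that moment. The run so far does not depend on the order. With probability $1/2$ the other job has size $2L$. In that case both can be complete only once
\[
X_i\ge\frac{L+s}3+\frac{2L-s}2\ge\frac{7L}6>1.1N .
\]
If the copy is also typical, then at every time either a side job is unfinished or $\delta^2I_i\ge\delta^2N/20=\epsilon$. Together with \eqref{eq:main}, this gives $\E[W(t)]\ge nNF(v)+\epsilon n\pi/2$. Integrating over $0\le t<nNm$,
\begin{equation}\label{eq:randalg}
\E[\ALG]\ge n^2N^2\int_0^\infty F^2+\epsilon n^2N\,\frac{\pi m}2 .
\end{equation}

\noindent{\bf Step 4: the optimum.}
Process the main jobs one at a time, in order of increasing size. Whenever a main job runs, serve the side jobs of its copy at rates $1$ and $2$, matched to their sizes. Finish any remaining side jobs at the end, in time at most $nN$.

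The expected cost of the main jobs is $\frac12n^2N^2\int_0^\infty F^2+O(n)$. The side jobs of a typical copy are done once all main jobs of size at most $1.05N$ are done, hence by time $2nN^2$. All side jobs are done by time $nN$ plus the sum of the main sizes. Since the copies are independent,
\[
2\,\E[\OPT]\le n^2N^2\int_0^\infty F^2+\epsilon n^2N\bigl[8N+4(1-\pi)(m+1)\bigr]+O(n).
\]
Subtracting this from \eqref{eq:randalg},
\[
\E[\ALG]-2\,\E[\OPT]\ge\epsilon n^2N\,(0.275m-8N-0.2)-O(n).
\]
The bracket is positive because $m\ge100N$. As $\E[\OPT]=O(n^2)$, the claim follows by taking $n$ large.
\end{proof}

\section{Utility design with release dates}\label{sec:design}

We now show that Corollary~\ref{cor:83} cannot be improved by much, even if jobs arrive over time. We first give a certificate for a class of utilities, and then choose the utilities so that the certificate holds. The proofs are in Section~\ref{app:design}.

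\subsection{Dual formulation}

A \emph{design} is a function $b(r,t)>0$, defined for $t\ge r\ge0$, which for each $r$ is piecewise constant in $t$ with finitely many pieces. Job $j$ is assigned the utility $w_jb(r_j,t)\ln y_j$. With $A(t)$ the set of released and unfinished jobs, the associated algorithm uses the rates
\begin{equation}\label{eq:rule}
y(t)\in\operatorname*{arg\,max}_{y\in\cP}\sum_{j\in A(t)}w_j\,b(r_j,t)\ln y_j ,
\end{equation}
and gives rate zero to all other jobs. It is deterministic and non-clairvoyant. The next theorem reduces its analysis to an inequality in three scalars, in which neither the polytope nor the sizes appear.

\begin{theorem}[Performance certificate]\label{thm:cert}
Let $b$ be a design, $\lambda>0$, and $h:\R_{>0}^2\to\R_{\ge0}$ a measurable function. Suppose that
\begin{equation}\label{eq:cert1}
\int_0^\infty h(\sigma,t)^2\dd\sigma\le\frac\lambda2\qquad\forall t>0,
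\end{equation}
and that for all $0\le r\le C$ and all $\sigma>0$ with $\sigma\ge\lambda r$,
\begin{equation}\label{eq:cert2}
\Bigl(\int_r^C\sqrt{b(r,t)}\,h(\sigma,t)\dd t\Bigr)^2\ge\frac12\Bigl(C+\int_r^Cb(r,t)\dd t\Bigr)-\sigma .
\end{equation}
Then the algorithm \eqref{eq:rule} is $2\lambda$-competitive.
\end{theorem}

As in \cite{IKM,JLM}, the proof compares the algorithm with the mean busy times of an optimal schedule. The function $h^2$ supplies the dual multipliers.

\subsection{The designed utilities}

In \eqref{eq:cert2}, the integral of $b$ acts as an expenditure. A job released at time $r$ has spent nothing during $[0,r)$, although this period counts towards its completion time. We let it make up for this during $[r,2r)$.

\begin{theorem}[Doubling the weight of recent jobs]\label{thm:design}
Let $b(r,t)=2$ for $r\le t<2r$, and $b(r,t)=1$ for $t\ge2r$. Then the algorithm \eqref{eq:rule} is $2.887$-competitive for polytope scheduling with arbitrary release dates.
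\end{theorem}

The rates change only at the times $r_j$, $2r_j$ and $C_j$, so the algorithm solves at most $3|J|$ concave programs. Combining Theorem~\ref{thm:design} with Corollary~\ref{cor:83} gives the following.

\begin{corollary}[The optimal deterministic ratio]
With or without release dates, the optimal competitive ratio of deterministic non-clairvoyant algorithms for polytope scheduling lies in $(8/3,\ 2.887]$.
\end{corollary}

\subsection{Appendix}\label{app:design}

\subsubsection*{Proof of Theorem~\ref{thm:cert}}
\begin{proof}
Let $z(\cdot)$ be any schedule that completes all jobs, with completion times $C_j^\star$. Write $b_j(t)=b(r_j,t)$ and $S_j=\int_{r_j}^{C_j}b_j$. By Proposition~\ref{prop:vi}, for all $s$ and $t$,
\[
\sum_{j\in A(t)}w_jb_j(t)\frac{z_j(s)}{y_j(t)}\le\sum_{j\in A(t)}w_jb_j(t).
\]
Multiply by $h(\lambda s,t)^2$ and integrate over $s$ and $t$. By \eqref{eq:cert1},
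\begin{equation}\label{eq:sum}
\sum_jw_j\int_{r_j}^{C_j^\star}\frac{z_j(s)}{p_j}\left[p_j\int_{r_j}^{C_j}\frac{b_j(t)h(\lambda s,t)^2}{y_j(t)}\dd t\right]\dd s\le\frac12\sum_jw_jS_j .
\end{equation}
Since $p_j=\int_{r_j}^{C_j}y_j$, the Cauchy--Schwarz inequality and \eqref{eq:cert2} show that the bracket is at least $\frac12(C_j+S_j)-\lambda s$. Moreover, $z_j/p_j$ is a probability density on $[r_j,C_j^\star]$. Hence \eqref{eq:sum} implies
\[
\frac12\sum_jw_j(C_j+S_j)-\lambda\sum_jw_jC_j^\star\le\frac12\sum_jw_jS_j,
\]
which is the claim.
\end{proof}

\subsubsection*{Proof of Theorem~\ref{thm:design}}
\begin{proof}
Define
\[
H(\sigma,t)\coloneqq
\begin{cases}
\dfrac{3\sqrt3}{16}\,\dfrac{t^2}{\sigma^{3/2}}&\text{if }t\le4\sigma/3,\\[3mm]
\sqrt{t-\sigma}&\text{if }t\ge4\sigma/3,
\end{cases}
\qquad h\coloneqq\frac{\partial H}{\partial t},\qquad\lambda\coloneqq\frac34+\ln2 .
\]
The two expressions for $H$ agree at $t=4\sigma/3$, and $2\lambda<2.887$. Condition \eqref{eq:cert1} holds because
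\[
\int_0^{3t/4}\frac{\dd\sigma}{4(t-\sigma)}+\int_{3t/4}^\infty\frac{27t^2}{64\sigma^3}\dd\sigma=\frac{\ln2}2+\frac38=\frac\lambda2 .
\]
Both sides of \eqref{eq:cert2} are homogeneous of degree one in $(r,C,\sigma)$. We may thus take $\sigma=1$, so that $r\le1/\lambda<0.7$. Write $H(t)=H(1,t)$. We have
\begin{equation}\label{eq:obstacle}
H(t)^2\ge t-1\qquad\forall t\ge0 .
\end{equation}
For $t\le4/3$ this is the inequality of arithmetic and geometric means applied to $27t^4/256$ and three copies of $1/3$. We distinguish two cases.

\smallskip\noindent{\bf Case 1: $C\ge1.85r$.}
Let $C'=\min\{C,2r\}$. Then $\int_r^Cb=C+C'-2r\le C$, so the right-hand side of \eqref{eq:cert2} is at most $C-1$. Since $1.85r<4/3$,
\[
H(C')\ge H(1.85r)=3.4225\,H(r)\ge(2+\sqrt2)H(r).
\]
Consequently
\[
\int_r^C\sqrt b\,h\dd t=H(C)+(\sqrt2-1)H(C')-\sqrt2\,H(r)\ge H(C),
\]
and \eqref{eq:cert2} follows from \eqref{eq:obstacle}.

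\smallskip\noindent{\bf Case 2: $C=\kappa r$ with $r>0$ and $1\le\kappa<1.85$.}
Now $b=2$ on $[r,C]$, and $C<4/3$. After division by $r$, condition \eqref{eq:cert2} reads
\[
f(r,\kappa)\coloneqq\frac{27}{128}(\kappa^2-1)^2r^3+\frac1r+1-\frac{3\kappa}2\ge0 .
\]
On $(0,0.7]\times[1,1.85]$ we have
\[
r^2\frac{\partial f}{\partial r}=\frac{81}{128}(\kappa^2-1)^2r^4-1<0.9-1,\qquad
\frac{\partial f}{\partial\kappa}=\frac{27}{32}\kappa(\kappa^2-1)r^3-\frac32<1.3-1.5 .
\]
Thus $f$ decreases in both variables, and $f(r,\kappa)\ge f(0.7,1.85)>0.07$.

Theorem~\ref{thm:cert} now gives the result.
\end{proof}

\section{Conclusions and outlook}

General packing constraints make non-clairvoyant scheduling strictly harder than it is on a single machine, for deterministic and randomized algorithms alike. In the deterministic case, a product construction turns aggregate profiles into instances that are hard for every algorithm. A simple choice of local utilities comes within $9\%$ of the resulting bound.

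\subsection{Further research directions}

\subsubsection*{The exact deterministic ratio}
In our instances the first completion in a group reveals its scale. Profiles that keep the scale uncertain for longer may give a larger bound. On the design side, the utilities in \eqref{eq:rule} ignore the service a job has already received, and this information may be useful.

\subsubsection*{The value of randomization}
A randomized algorithm can accelerate a small sample of jobs in order to learn the scale of a group early. We do not know whether this leads to a ratio below $8/3$ on all polytopes.

\subsubsection*{Few resources}
Our polytopes have a very large number of constraints. It remains open how the optimal ratio depends on this number.

\end{document}
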